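\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}

\title[Invariant subalgebras for linear groups]{A classification of invariant von Neumann subalgebras for linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a countable i.c.c.\ linear group. We prove that every $G$-invariant von Neumann subalgebra of $L(G)$ is graded by the cosets of a virtually abelian normal subgroup. In characteristic zero this subgroup is abelian, and we classify all invariant subalgebras in terms of the action of $G$ on its dual. For i.c.c.\ arithmetic groups with higher rank semisimple Levi factor and arbitrary unipotent radical, the invariant subalgebras are the fixed point algebras $L(N)^F$, where $N\lhd G$ and $F$ is a finite group of automorphisms of an explicit form. We also obtain a finitely presented metabelian i.c.c.\ group with the ISR property.
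\end{abstract}

\maketitle

\section{Introduction}

A countable group $G$ acts on its von Neumann algebra $L(G)$ by conjugation, and a von Neumann subalgebra preserved by this action is called \emph{invariant}. The basic problem is to find all such subalgebras. Following Amrutam and Jiang \cite{aj}, $G$ has the \emph{ISR property} if the only ones are the algebras $L(N)$ of normal subgroups $N\lhd G$.

After work on invariant subfactors by Alekseev--Brugger \cite{ab} and Chifan--Das \cite{cd}, Kalantar and Panagopoulos \cite{kp} proved this property for higher rank lattices. It was then established for negatively curved groups \cite{aj,cds}. Jiang and Zhou \cite{jz} found the first infinite amenable example, the finitary symmetric group, and Dudko and Jiang \cite{dj} extended their method. Recently Amrutam, Klisse and Pagliero \cite{akp} proved the property for all groups without mixed identities. For an arbitrary group, Amrutam, Hartman and Oppelmayer \cite{aho} showed that amenable invariant subalgebras are supported on the amenable radical.

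The ISR property fails whenever $G$ has an abelian normal subgroup of exponent greater than two \cite[Example 3.5]{aj}. This includes every arithmetic group with non-trivial unipotent radical. As Jiang and Xu point out \cite{jx}, the classification problem has been solved for only a few groups without the ISR property. These are a finitary affine group over $\F_2$ \cite{adjs}, the groups $\Z^n\rtimes SL_n(\Z)$ \cite{jliu,jli}, and certain groups built from the affine group of a field \cite{jx}. The lamplighter group is also studied in \cite{adjs}. Each argument depends on special features of the group.

We treat the problem for all i.c.c.\ linear groups. For $R\lhd G$, we call a subalgebra $P\subseteq L(G)$ \emph{$R$-graded} if, whenever $\sum_k x(k)u_k$ lies in $P$, so does the partial sum $\sum_{k\in gR}x(k)u_k$ over each coset. Thus the $\{e\}$-graded subalgebras are the subgroup algebras. Our main theorem holds for equationally Noetherian groups. This class contains the linear groups over any field, the finitely generated metabelian groups and the free solvable groups \cite{bryant,bmr,gr}.

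\begin{thm}\label{thm: grading}
Let $G$ be a countable i.c.c.\ group which is linear or, more generally, equationally Noetherian. Then every invariant von Neumann subalgebra of $L(G)$ is $R$-graded for some virtually abelian normal subgroup $R\lhd G$. If $G$ is torsion-free, or linear in characteristic zero, then $R$ can be taken abelian.
\end{thm}

In particular, such a group has the ISR property if it has no non-trivial abelian normal subgroup, which recovers the result of \cite{kp}. The main use of the theorem is for groups which do have such subgroups.

Let $A\lhd G$ be abelian and let $X=\widehat A$, with Haar measure $\mu$, so that $L(A)=L^\infty(X,\mu)$. For a $G$-factor $\pi:X\to Y$, we give fibre products over $Y$ the relatively independent measure. Measurable objects which agree almost everywhere are identified.

\begin{definition}\label{def: triple}
An \emph{invariant triple} $(\pi,N,c)$ over $A$ consists of
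\begin{enumerate}
\item a factor $\pi:X\to Y$ of the action $G\curvearrowright(X,\mu)$;
\item a measurable field $(N_\omega)_{\omega\in Y}$ of subgroups $A\leq N_\omega\leq G$ with $N_{t\omega}=tN_\omega t^{-1}$ for $t\in G$;
\item a measurable family $c_{\chi,\chi'}\in\Hom(N_{\pi(\chi)},\T)$, indexed by $X\times_YX$, such that $c_{\chi,\chi'}(a)=\chi'(a)/\chi(a)$ for $a\in A$, and
\[
c_{\chi,\chi'}c_{\chi',\chi''}=c_{\chi,\chi''},\qquad c_{t\chi,t\chi'}(tgt^{-1})=c_{\chi,\chi'}(g).
\]
\end{enumerate}
For $g\in G$, let $V_g$ be the space of all $f\in L^\infty(X)$ which vanish where $g\notin N_{\pi(\chi)}$ and satisfy $f(\chi)=c_{\chi,\chi'}(g)f(\chi')$ elsewhere. We write $P(\pi,N,c)$ for the weakly closed span of the spaces $V_gu_g$.
\end{definition}

\begin{thm}\label{thm: classification}
Let $G$ be a countable i.c.c.\ group which is linear in characteristic zero, or torsion-free and equationally Noetherian. Then the invariant von Neumann subalgebras of $L(G)$ are exactly the algebras $P(\pi,N,c)$, where $(\pi,N,c)$ is an invariant triple over an abelian normal subgroup $A\lhd G$. For fixed $A$, distinct triples give distinct subalgebras.
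\end{thm}

This reduces the classification problem to commutative ergodic theory. None of the three ingredients can be omitted in this generality (Remark \ref{rem: sharp}). For higher rank arithmetic groups we determine the triples, and the ISR property turns out to fail only by a finite group.

\begin{thm}\label{thm: arithmetic}
Let $\mathbf H$ be a connected linear algebraic $\Q$-group with unipotent radical $\mathbf U$. Assume that $\mathbf H/\mathbf U$ is semisimple and that every simple factor of $(\mathbf H/\mathbf U)(\R)$ has real rank at least two. Let $G\leq\mathbf H(\Q)$ be an i.c.c.\ arithmetic subgroup. Then the invariant von Neumann subalgebras of $L(G)$ are exactly the fixed point algebras $L(N)^F$, where $N\lhd G$ and $F$ is a finite group, normalized by $G$, of automorphisms of $L(N)$ of the form
\[
u_k\mapsto\eta(k)u_{\vartheta(k)k},\qquad \eta\in\Hom(N,\T),\quad\vartheta\in\Hom(N,Z(N)).
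\]
\end{thm}

There is no assumption on $\mathbf U$ beyond what the i.c.c.\ condition imposes. The case $\Z^n\rtimes SL_n(\Z)$, $n\geq3$, is due to Jiang and Li \cite{jli}. Our method also applies to thin groups and to solvable groups.

\begin{cor}\label{cor: torus}
Let $\Gamma\leq GL_n(\Z)$ be an infinite group all of whose finite index subgroups act irreducibly on $\Q^n$. Then every invariant von Neumann subalgebra of $L(\Z^n\rtimes\Gamma)$ comes from a normal subgroup or is contained in $L(\Z^n)$.
\end{cor}

\begin{cor}\label{cor: metabelian}
Let $A=\F_2[z,z^{-1},(1+z)^{-1}]$ and let $\Gamma=\langle z,1+z\rangle\cong\Z^2$ act on $A$ by multiplication. Then the metabelian group $A\rtimes\Gamma$ has the ISR property. It contains a normal subgroup of index four which does not.
\end{cor}

This group is finitely presented, being obtained from Baumslag's group \cite{baumslag} by adding one relation. We know of no earlier infinite solvable group with the ISR property.

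We outline the proof of Theorem \ref{thm: grading}. Let $E$ be the conditional expectation onto $P$. The smallest possible $R$ is generated by the Fourier supports of the elements $u_g^*E(u_g)$, and these elements commute with $P$. If $x\in P$ and $y\in P'\cap L(G)$, then $x$ commutes with every conjugate of $y$. We conjugate by a Zariski generic sequence and compare Fourier coefficients.

Sequences of this kind are used in \cite{akp}, for groups with no mixed identities. Groups with non-trivial abelian normal subgroups do satisfy mixed identities, and the new point is to exploit them. Each pair of elements in the supports of $x$ and $y$ satisfies a specific identity (Lemma \ref{lem: matching}). An argument on level sets, in the spirit of the Schur--Wielandt principle \cite{wielandt}, then forces $R$ to be virtually abelian. For Theorem \ref{thm: arithmetic} we encode a triple as an invariant measure on a compact abelian Lie group and apply Ratner's theorem. This follows the classical route from joinings to factors, as in \cite{witte,el}.

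\subsection*{Structure of the paper}
Section \ref{section: preliminaries} covers the Zariski topology, graded subalgebras and the facts we need about arithmetic groups. The theorems and their corollaries are proved in Section \ref{section: proofs}.

\subsection*{Notations and conventions}
\begin{itemize}
\item Groups denoted by $G$ are countable, and subalgebras are unital von Neumann subalgebras. Conditional expectations preserve the canonical trace.
\item For $x=\sum_gx(g)u_g\in L(G)$, we set $\supp x=\{g:x(g)\neq0\}$. The support of a subalgebra is the union of the supports of its elements.
\item We write $g^t=tgt^{-1}$, $g^{-t}=(g^t)^{-1}$ and $x^t=u_txu_t^*$.
\item For $A\lhd G$ abelian, $\bar g$ is the automorphism $a\mapsto a^g$ of $A$. We write $A$ additively when computing with endomorphisms.
\end{itemize}

\section{Preliminaries}\label{section: preliminaries}

A group $G$ is \emph{equationally Noetherian} if every system of equations in finitely many variables, with coefficients in $G$, is equivalent to a finite subsystem. The \emph{Zariski topology} on $G$ has as a closed subbasis the sets $\{t:w(t)=e\}$, where $w\in G*\langle t\rangle$. For equationally Noetherian groups this topology is Noetherian \cite{bmr}, and this is all we use. The next lemma is standard \cite{bryant}.

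\begin{lem}\label{lem: Zariski}
Let $G$ be equationally Noetherian.
\begin{enumerate}
\item Every subset of $G$ has the same centralizer as one of its finite subsets.
\item There are a finite index normal subgroup $G^0\lhd G$ and a sequence $(t_n)$ in $G^0$ such that, for each $w\in G*\langle t\rangle$, either $w(t)=e$ for all $t\in G^0$ or $w(t_n)\neq e$ for all large $n$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds because centralizers are closed. For (2), left translations permute the finitely many irreducible components of $G$. Some point lies in only one component, so every point does. Hence the component $G^0$ of $e$ is a subgroup, and the other components are its cosets. It is normal because conjugations are homeomorphisms. Enumerate the words which are not identically trivial on $G^0$. By irreducibility, we can choose $t_n\in G^0$ outside the solution sets of the first $n$ of them.
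\end{proof}

If $G$ is i.c.c., then only $e$ commutes with $G^0$. We use this repeatedly.

Let $P\subseteq L(G)$ be invariant, with conditional expectation $E$. Then $E(x^t)=E(x)^t$, and the coefficient of $E(u_g)$ at $g$ is $\|E(u_g)\|_2^2$. Put
\[
\Delta=\bigcup_{g\in G}\supp\big(u_g^*E(u_g)\big),\qquad R(P)=\langle\Delta\rangle .
\]

\begin{lem}\label{lem: R}
The subgroup $R=R(P)$ is normal and $P$ is $R$-graded. Moreover, $\Delta\subseteq\langle\supp P\rangle$ and $\Delta\subseteq\supp(P'\cap L(G))$.
\end{lem}
\begin{proof}
The set $\Delta$ is conjugation invariant, so $R$ is normal. The orthogonal projection $E$ preserves each space $\ell^2(gR)$, so it commutes with the projection onto that space. Thus $P$ is $R$-graded. If $k\in\supp E(u_g)$, then both $g$ and $k$ lie in $\supp P$, which gives the first inclusion. The second follows from the well-known fact that $u_g^*E(u_g)\in P'$ \cite[Proposition 2.1]{adjs}. Indeed, for $x\in P$ we have $xu_g^*E(u_g)=u_g^*E(x^gu_g)=u_g^*E(u_g)x$.
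\end{proof}

Next we describe the subalgebras graded by an abelian normal subgroup. This needs no assumption on $G$.

\begin{proposition}\label{prop: triples}
Let $A\lhd G$ be abelian. Then $(\pi,N,c)\mapsto P(\pi,N,c)$ is a bijection from the invariant triples over $A$ onto the $A$-graded invariant subalgebras of $L(G)$.
\end{proposition}
\begin{proof}
Given a triple, the spaces $V_g$ are weakly closed and satisfy
\begin{equation}\label{eq: V}
u_a^*\in V_a,\qquad V_gV_k\subseteq V_{kg},\qquad V_g^*=V_{g^{-1}},\qquad (V_g)^t=V_{g^t}
\end{equation}
for $a\in A$ and $g,k,t\in G$. So $V_gu_g$ depends only on the coset $Ag$. Also $V_gu_gV_hu_h=V_gV_{h^g}u_{gh}\subseteq V_{gh}u_{gh}$ and $(V_gu_g)^*=V_{g^{-1}}u_{g^{-1}}$. It follows that $P=P(\pi,N,c)$ is an $A$-graded invariant subalgebra with $P\cap L(A)u_g=V_gu_g$.

Note that $V_e=L^\infty(Y)$. By Fubini's theorem and measurable selection, there is a measurable section $s:Y\to X$ such that the cocycle identity holds for almost every $(\chi,\chi')$ with $\chi''=s(\pi(\chi))$. Put $w_g(\chi)=c_{\chi,s(\pi(\chi))}(g)$ if $g\in N_{\pi(\chi)}$, and $w_g(\chi)=0$ otherwise. Then $w_g\in V_g$, and
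\begin{equation}\label{eq: recover}
N_{\pi(\chi)}=\{g:w_g(\chi)\neq0\},\qquad c_{\chi,\chi'}(g)=w_g(\chi)/w_g(\chi').
\end{equation}
These formulas hold with any element of $V_g$ of maximal support in place of $w_g$. So $P$ determines the triple.

Conversely, let $P$ be invariant and $A$-graded. Define $V_g=\{f\in L(A):fu_g\in P\}$ and write $V_e=L^\infty(Y)$. The first and last relations in \eqref{eq: V} are clear. Closure of $P$ under products gives $V_gV_{h^g}\subseteq V_{gh}$, which is the second. Closure under adjoints gives $V_g^*=(V_{g^{-1}})^g=V_{g^{-1}}$.

In particular $V_gV_g^*\subseteq V_e$, and $V_g$ contains the polar part of each of its elements. Summing a maximal family of these with disjoint supports, we find $w_g\in V_g$ such that $|w_g|$ is a projection in $V_e$ and $V_g=V_ew_g$. Define $N$ and $c$ by \eqref{eq: recover}. They do not depend on the choice of $w_g$. By \eqref{eq: V}, almost every $N_\omega$ is a subgroup containing $A$, almost every $c_{\chi,\chi'}$ is a homomorphism with the required values on $A$, and both families are equivariant. A function $f$ satisfies the conditions in Definition \ref{def: triple} exactly when $f=f|w_g|$ and $fw_g^*\in L^\infty(Y)$, that is, when $f\in V_g$. Hence $P=P(\pi,N,c)$.
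\end{proof}

\begin{remark}\label{rem: ergodic}
A subgroup of $G$ acts ergodically on $X=\widehat A$ if it has no finite orbit on $A\setminus\{e\}$. When $G$ is i.c.c., this applies to every finite index subgroup $G_1$. Any $G_1$-equivariant measurable map from $X$ to a countable $G_1$-set is then constant, because a value taken with positive probability has a stabilizer of finite index.
\end{remark}

We turn to arithmetic groups. For their basic structure we refer to \cite{margulis,raghunathan}. An \emph{invariant random subgroup} of a group is a random subgroup whose law is conjugation invariant. We use two deep results.
\begin{itemize}
\item (Stuck--Zimmer \cite{sz}.) Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group with finite center whose simple factors have real rank at least two. Then every invariant random subgroup of $\Gamma$ is almost surely finite or of finite index.
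\item (Ratner \cite{ratner}; see also \cite{shah}.) Let $\mathcal G$ be a connected Lie group, $\Lambda$ a lattice in it, and $H\leq\mathcal G$ a subgroup generated by Ad-unipotent one-parameter subgroups. Then every ergodic $H$-invariant probability measure on $\mathcal G/\Lambda$ is invariant under, and carried by one orbit of, a closed subgroup containing $H$.
\end{itemize}

\begin{lem}\label{lem: arithmetic}
Let $G$ be as in Theorem \ref{thm: arithmetic}.
\begin{enumerate}
\item Every invariant random subgroup of $G$ is almost surely finitely generated. In particular, normal subgroups are finitely generated.
\item Let $N_1,N_2\lhd G$ and $K=\Hom(N_1,\T)\times\Hom(N_2,\T)$. Then every ergodic $G$-invariant probability measure on $K$ is a countable convex combination of Haar measures on cosets of subtori.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The group $G\cap\mathbf U$ is finitely generated and nilpotent. The quotient $G/(G\cap\mathbf U)$ is virtually a direct product of lattices to which the Stuck--Zimmer theorem applies. So $G$ has a finite subnormal series whose quotients are finite, finitely generated abelian, or such lattices. An invariant random subgroup of $G$ induces one in each quotient. All of these are almost surely finitely generated, and (1) follows.

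(2) Let $N\lhd G$. The same argument shows that $N/(N\cap\mathbf U)$ is an iterated extension of groups with property (T), so its abelianization is finite. Therefore $\Hom(N,\R)$ embeds equivariantly into
\[
\Hom(N\cap\mathbf U,\R)=(\mathfrak n/[\mathfrak n,\mathfrak n])^*,
\]
where $\mathfrak n$ is the real Lie algebra of the Zariski closure of $N\cap\mathbf U$. Since $G$ is Zariski dense in $\mathbf H$, its action on $\Hom(N,\R)$ extends to a rational representation of $\mathbf H$. So the same is true for the Lie algebra $V$ of the compact Lie group $K$. Write the identity component of $K$ as $V/V_\Z$.

The group $H=\mathbf H(\R)^\circ$ is generated by unipotent one-parameter subgroups. Each component of $K$ contains a torsion point, and torsion points have finite $G$-orbits. Hence some finite index subgroup $G_1\leq G\cap H$ fixes a point in each component. It therefore suffices to consider an ergodic $G_1$-invariant measure $\nu$ on $V/V_\Z$.

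As $G_1$ is a lattice in $H$, inducing $\nu$ gives an ergodic $H$-invariant probability measure on $(H\ltimes V)/(G_1\ltimes V_\Z)$. The closed subgroup given by Ratner's theorem has the form $H\ltimes W$, with $W\leq V$ closed and $H$-invariant. Thus $\nu$ is $W$-invariant and is carried by the $G_1$-translates of one $W$-orbit. A $W$-orbit with a finite non-zero invariant measure is compact, so it is a finite union of cosets of a subtorus.
\end{proof}

\section{Proofs}\label{section: proofs}

Throughout this section $G$ is i.c.c.\ and equationally Noetherian, and $G^0$ and $(t_n)$ are as in Lemma \ref{lem: Zariski}. We fix an invariant subalgebra $P\subseteq L(G)$ and put
\[
Q=P'\cap L(G),\qquad S=\supp P,\qquad T=\supp Q .
\]
The algebra $Q$ is invariant. The sets $S$ and $T$ are symmetric and conjugation invariant.

\begin{lem}\label{lem: matching}
For $g\in S$ and $h\in T$, there is a unique pair $(g',h')\in G\times G$ such that
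\begin{equation}\label{eq: identity}
gh^t=h'^{\,t}g'\qquad\text{for all }t\in G^0 .
\end{equation}
Moreover, $x(g)y(h)=x(g')y(h')$ for all $x\in P$ and $y\in Q$.
\end{lem}
\begin{proof}
Suppose that $k_1l_1^t=k_2l_2^t$ for all $t\in G^0$. Then $(l_1l_2^{-1})^t$ does not depend on $t$, so $l_1=l_2$ and $k_1=k_2$. The same holds for the identity $l_1^tk_1=l_2^tk_2$, which proves uniqueness.

Consider the bilinear forms
\[
\beta_n(x,y)=(xy^{t_n})(gh^{t_n}),\qquad \beta_n'(x,y)=(y^{t_n}x)(gh^{t_n}).
\]
By the Cauchy--Schwarz inequality, both are bounded by $\|x\|_2\|y\|_2$. Fix $k,l\in G$ and let $n$ be large. By Lemma \ref{lem: Zariski} and the previous paragraph, $\beta_n(u_k,u_l)$ is $1$ if $(k,l)=(g,h)$ and is $0$ otherwise. Likewise, $\beta_n'(u_k,u_l)$ is $1$ if $(g',h')=(k,l)$ solves \eqref{eq: identity} and is $0$ otherwise.

By density, $\beta_n(x,y)\to x(g)y(h)$ for all $x,y\in L(G)$. Also $\beta_n'(x,y)$ tends to $x(g')y(h')$ if \eqref{eq: identity} has a solution, and to $0$ if it has none. For $x\in P$ and $y\in Q$ the two forms agree. Choosing $x$ and $y$ with $x(g)y(h)\neq0$ shows that a solution exists, and the formula follows.
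\end{proof}

Conjugating \eqref{eq: identity} gives $g^sh^t=h'^{\,t}g'^{\,s}$ for all $s,t\in G^0$. Comparing two values of $s$, or two values of $t$, we obtain
\begin{align}
h^{-1}\,(g^{-s}g^{t})\,h&=g'^{\,-s}g'^{\,t},\label{eq: left}\\
g\,(h^{s}h^{-t})\,g^{-1}&=h'^{\,s}h'^{\,-t}\label{eq: right}
\end{align}
for all $s,t\in G^0$. Let $B$ be the subgroup generated by the elements $g^{-s}g^t$, with $g\in S$ and $s,t\in G^0$. It is normal in $G$.

\begin{proposition}\label{prop: finite action}
A finite index subgroup of $\langle T\rangle$ centralizes $B$.
\end{proposition}
\begin{proof}
Write $g'=\alpha_h(g)$ and $h'=\rho_g(h)$. If $\alpha_h(g)=\alpha_h(k)$, then \eqref{eq: left} gives $g^{-s}g^t=k^{-s}k^t$ for all $s,t\in G^0$. So $kg^{-1}$ commutes with $G^0$, and $k=g$. Thus each $\alpha_h$ is injective. By \eqref{eq: right}, so is each $\rho_g$.

Fix $x\in P$ and $y\in Q$. For $g\in\supp x$ and $h\in\supp y$, Lemma \ref{lem: matching} gives
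\begin{equation}\label{eq: modulus}
|x(g)|\,|y(h)|=|x(\alpha_hg)|\,|y(\rho_gh)|.
\end{equation}
List the non-zero values of $g\mapsto|x(g)|$ in decreasing order, and let $L_1,L_2,\ldots$ be the corresponding level sets. They are finite. We claim that $\alpha_h(L_j)=L_j$ for all $h\in\supp y$.

Assume this for the indices less than $j$, and let $g\in L_j$. By injectivity, $\alpha_hg$ lies in no earlier level set, so $|x(\alpha_hg)|\leq|x(g)|$. Then \eqref{eq: modulus} gives $|y(\rho_gh)|\geq|y(h)|$ for all $h\in\supp y$. On the other hand, $\rho_g$ is injective, so
\[
\sum_{h\in\supp y}|y(\rho_gh)|^2\leq\sum_{h\in\supp y}|y(h)|^2 .
\]
Hence equality holds for every $h$, and $\alpha_hg\in L_j$. This proves the claim.

Since $y$ was arbitrary, $\alpha_h(L_j)=L_j$ for all $h\in T$. By \eqref{eq: left}, for fixed $s,t\in G^0$ the finite set $\{g^{-s}g^t:g\in L_j\}$ is normalized by $\langle T\rangle$. Since $x$ was arbitrary, every generator of $B$ has finitely many conjugates under $\langle T\rangle$. By Lemma \ref{lem: Zariski}(1), the centralizer of $B$ is the centralizer of finitely many of these generators.
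\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm: grading}]
We take $R=R(P)$. By Lemma \ref{lem: R}, $P$ is $R$-graded and $R\subseteq\langle S\rangle\cap\langle T\rangle$.

\textbf{Step 1}: $R$ is virtually abelian.

Let $R_0=C_R(B)$. It is normal in $G$, and it has finite index in $R$ by Proposition \ref{prop: finite action}. Modulo $B$, the group $G^0$ centralizes $S$, hence also $R$. So
\begin{equation}\label{eq: mod B}
r^tr^{-1}\in B\cap R\qquad(r\in R,\ t\in G^0).
\end{equation}
For $r\in R_0$ this element lies in $B\cap R_0$, which is central in $R_0$. Therefore $[r_1,r_2]^t=[r_1,r_2]$ for all $r_1,r_2\in R_0$ and $t\in G^0$. It follows that $[r_1,r_2]=e$, so $R_0$ is abelian.

From now on, assume that $G$ is torsion-free or linear in characteristic zero. Then its abelian normal subgroups are torsion-free. Indeed, in the linear case the elements of order dividing $m$ in such a subgroup are simultaneously diagonalizable. They form a finite normal subgroup of $G$, which must be trivial.

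Put $A=C_R(R_0)\lhd G$. Its center has finite index, so its commutator subgroup is finite by Schur's theorem, hence trivial. Thus $A$ is torsion-free abelian, $[R:A]<\infty$ and $C_R(A)=A$. Also $B\cap R\subseteq A$. We will show that $R=A$.

\textbf{Step 2}: $R$ fixes $P\cap L(A)$ pointwise.

Let $f\in P\cap L(A)$, $a\in\supp f$ and $h\in\Delta\subseteq T$. By \eqref{eq: mod B}, $h^t\in hA$ for all $t\in G^0$, so $ah^t=h^t(h^{-1}ah)$. This identifies the pair in Lemma \ref{lem: matching}. Choosing $y\in Q$ with $y(h)\neq0$, we get $f(a)=f(h^{-1}ah)$. So $f^h$ agrees with $f$ on $\supp f$. As they have the same $2$-norm, $f^h=f$. The claim follows because $\Delta$ generates $R$.

\textbf{Step 3}: $E(u_g)\in L(A)u_g$ for every $g\in G$.

Suppose that $x=E(u_g)\neq0$. Write $x=\sum_{i=1}^mf_iu_{g_i}$, where $0\neq f_i\in L(A)$ and the $g_i\in gR$ lie in distinct cosets of $A$. Since $C_R(A)=A$, the automorphisms $\bar g_i$ are distinct.

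Every element of $R\setminus A$ has infinitely many $A$-conjugates, so $L(A)'\cap L(R)=L(A)$. Hence the expectation of any $v\in L(R)$ onto $L(A)$ lies in the closed convex hull of $\{v^b:b\in A\}$. We apply this to $v=x^ax^*\in P\cap L(R)$ and find that
\[
\sum_{i=1}^m|f_i|^2u_{(1-\bar g_i)a}\in P\cap L(A)\qquad(a\in A).
\]
By Step 2, for all $r\in R$ and $a\in A$,
\begin{equation}\label{eq: compare}
\sum_{i=1}^m|f_i|^2u_{(1-\bar g_i)a}=\sum_{j=1}^m(|f_j|^2)^r\,u_{\bar r(1-\bar g_j)a}.
\end{equation}

Distinct endomorphisms $\phi_1,\ldots,\phi_p$ of $A$ are independent in the following sense: if $d_l\in L(A)$ and $\sum_ld_lu_{\phi_la}=0$ for all $a$, then every $d_l$ is zero. To see this, choose $a$ with the $\phi_la$ distinct, which is possible as $A$ is torsion-free. Replace $a$ by $na$, multiply by $u_{n\phi_la}^*$, and take the weak limit as $n\to\infty$.

So \eqref{eq: compare} shows that for each $i$ and $r$ there is $j$ with $1-\bar g_i=\bar r(1-\bar g_j)$. Equivalently, $\bar r-(1-\bar g_i)=\bar r\bar g_j$. Let $\bar R$ be the finite image of $R$ in the automorphism group of $A$. We have shown that subtracting $1-\bar g_i$ maps $\bar R$ into $\bar R\bar g$. These sets have the same size, so the map is a bijection. Summing over $\bar R$ gives
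\[
|\bar R|\,(1-\bar g_i)=\sum_{\bar r\in\bar R}\bar r\,(1-\bar g).
\]
The right side does not depend on $i$, and $A$ is torsion-free. Hence $m=1$. Since $g\in\supp x$, we have $x\in L(A)u_g$.

Step 3 says that $\Delta\subseteq A$. So $R=A$ is abelian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: classification}]
Combine Theorem \ref{thm: grading} with Proposition \ref{prop: triples}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: arithmetic}]
The algebras $L(N)^F$ in the statement are clearly invariant. Conversely, let $P$ be invariant. By the proof of Theorem \ref{thm: grading} and Lemma \ref{lem: arithmetic}(1), $A=R(P)$ is free abelian of finite rank. So $X=\widehat A$ is a torus. Write $P=P(\pi,N,c)$ for a triple over $A$.

\textbf{Step 1}: the field $N_\omega$ is constant.

This field is an invariant random subgroup of $G$. By Lemma \ref{lem: arithmetic}(1), it takes values in the countable set of finitely generated subgroups. By Remark \ref{rem: ergodic}, it is equal to a single normal subgroup $N$, and $P\subseteq L(N)$. Every coset of $A$ in $N$ meets $S$, and $A\subseteq\langle S\rangle$ by Lemma \ref{lem: R}. Hence $N$ is generated by $S$, and so by a finite subset $S_0\subseteq S$.

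\textbf{Step 2}: $P$ is determined by a family of cosets of subtori.

Let $K=X\times\Hom(N,\T)$, and define $p_1,p_2:K\to X$ by $p_1(\chi,\psi)=\chi$ and $p_2(\chi,\psi)=\chi\cdot\psi|_A$. Let $\lambda$ be the image of the measure on $X\times_YX$ under $(\chi,\chi')\mapsto(\chi,c_{\chi,\chi'})$. It is $G$-invariant, and both $p_1$ and $p_2$ send it to $\mu$. For $g\in N$, a function $f\in L^\infty(X)$ lies in $V_g$ exactly when
\begin{equation}\label{eq: invariance}
f(\chi)=\psi(g)\,f(\chi\cdot\psi|_A)
\end{equation}
for $\lambda$-almost every $(\chi,\psi)$.

Let $\mathcal M$ be the set of Haar measures $m$ on cosets of subtori of $K$ such that $(p_1)_*m=(p_2)_*m=\mu$, and \eqref{eq: invariance} holds $m$-almost everywhere for all $g\in N$ and $f\in V_g$. Since $\mu$ is ergodic, almost every ergodic component of $\lambda$ is sent to $\mu$ by both $p_1$ and $p_2$. Decompose such a component by Lemma \ref{lem: arithmetic}(2). Each coset that occurs is mapped onto $X$ by both $p_1$ and $p_2$, because cosets of proper subtori of $X$ are $\mu$-null.

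For a measure with these two marginals, it suffices to check \eqref{eq: invariance} on a countable $\|\cdot\|_2$-dense subset of each $V_g$. So almost every component of $\lambda$ is a combination of measures in $\mathcal M$. Consequently, $f\in V_g$ if and only if \eqref{eq: invariance} holds $m$-almost everywhere for every $m\in\mathcal M$.

\textbf{Step 3}: each $m\in\mathcal M$ is carried by the graph of an affine map.

Suppose that $(1,\zeta)$ lies in the subtorus associated with $m$. Then $m$ is invariant under translation by $(1,\zeta)$. Compare \eqref{eq: invariance} at $(\chi,\psi)$ and at $(\chi,\psi\zeta)$, and use $(p_2)_*m=\mu$. We get $f(\chi)=\zeta(g)f(\chi\cdot\zeta|_A)$ almost everywhere, for all $f\in V_g$. This says that the automorphism $u_k\mapsto\zeta(k)u_k$ of $L(N)$ fixes $P$ pointwise. So $\zeta=1$ on $S$, hence on $N$.

Thus $p_1$ maps the subtorus isomorphically onto $X$. By duality, there are $\eta\in\Hom(N,\T)$ and $\vartheta\in\Hom(N,A)$ such that $m$ is carried by the graph of $\chi\mapsto(\chi\circ\vartheta)\eta$. Since $p_2$ maps this graph onto $X$, the endomorphism $a\mapsto\vartheta(a)a$ of $A$ is injective. Then $k\mapsto\vartheta(k)k$ is injective on $N$, and
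\begin{equation}\label{eq: sigma}
\sigma(u_k)=\eta(k)u_{\vartheta(k)k}
\end{equation}
defines an isometry of $\ell^2(N)$. Equation \eqref{eq: invariance} holds $m$-almost everywhere exactly when $\sigma(fu_g)=fu_g$.

\textbf{Step 4}: $P$ is the fixed point algebra of a finite group.

Let $F$ be the set of all isometries of the form \eqref{eq: sigma}, with $\eta\in\Hom(N,\T)$ and $\vartheta\in\Hom(N,A)$, which fix $P$ pointwise. It is closed under composition and under conjugation by $G$. Its elements preserve each $\ell^2(Ag)$. So by Steps 2 and 3, $P$ is the set of elements of $L(N)$ fixed by $F$.

For $k\in S_0$, choose $x\in P$ with $x(k)\neq0$. Every $\sigma\in F$ satisfies $x(\vartheta(k)k)=\eta(k)x(k)$. As $x\in\ell^2(N)$, this leaves finitely many possibilities for $(\vartheta(k),\eta(k))$. Since $S_0$ generates $N$, the set $F$ is finite. A finite monoid of isometries is a group.

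It remains to show that $\vartheta$ takes values in $Z(N)$ for each $\sigma\in F$. Let $n\in N$. The conjugate $\sigma'$ of $\sigma$ by $n$ corresponds to the homomorphism $k\mapsto\vartheta(k)^n$. Hence the homomorphism $\delta:N\to A$ corresponding to $\sigma'\sigma^{-1}\in F$ takes values in $[A,N]\subseteq\ker\delta$. It follows that $(\sigma'\sigma^{-1})^j$ corresponds to $k\mapsto\delta(k)^j$. Since $F$ is finite and $A$ is torsion-free, $\delta$ is trivial. Thus $\vartheta(k)^n=\vartheta(k)$ for all $k,n\in N$. So $k\mapsto\vartheta(k)k$ is an automorphism of $N$, and $\sigma$ is an automorphism of $L(N)$ of the required form.
\end{proof}

Both corollaries use the following criterion.

\begin{lem}\label{lem: finite fibres}
Let $P=P(\pi,N,c)$ for a triple over $A$ whose field is a constant subgroup $N$. Assume that $[A,N]$ has finite index in $A$. Assume also that $N/A$ is finite, or that $N$ has no finite orbit on $A\setminus\{e\}$. Then $P$ comes from a normal subgroup.
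\end{lem}
\begin{proof}
Each $c_{\chi,\chi'}$ is trivial on $[A,N]$, so $\chi'/\chi$ lies in the finite group $[A,N]^\perp\leq X$. Let $G_1$ be the finite index subgroup of $G$ fixing this group pointwise. For $\kappa\in[A,N]^\perp$, restrict the measure on $X\times_YX$ to the set $\{\chi'=\chi\kappa\}$. By ergodicity of $G_1$, its first marginal is a multiple of $\mu$.

Whenever this multiple is non-zero, $\chi\mapsto c_{\chi,\chi\kappa}$ is a $G_1$-equivariant map into the set of characters of $N$ extending $\kappa$. If $N/A$ is finite, this set is finite. In the other case, $N\cap G_1$ acts trivially on it and ergodically on $X$. Either way, the map is a constant $\eta_\kappa$ by Remark \ref{rem: ergodic}. So $P$ is the subalgebra of $L(N)$ fixed by the automorphisms $u_k\mapsto\eta_\kappa(k)u_k$. That is, $P=L(\bigcap_\kappa\ker\eta_\kappa)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: torus}]
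Let $A=\Z^n$ and $G=A\rtimes\Gamma$. This group is linear and i.c.c. A normal subgroup containing some $g\notin A$ contains $(1-\bar g)A\neq0$, hence a finite index subgroup of $A$. As $g$ does not centralize that subgroup, every abelian normal subgroup of $G$ lies in $A$. So $P=P(\pi,N,c)$ for a triple over $A$.

We show that the field is constant. Let $q_g\in L(A)$ be the indicator function of $\{\chi:g\in N_{\pi(\chi)}\}$. If $h\in N_\omega$, then $N_{h^{-1}\omega}=N_\omega$. So $q_g$ commutes with every $V_hu_h$, that is, $q_g\in Q$.

Suppose that $q_g$ is not scalar. Choose $0\neq b\in\supp q_g$ and $k\in S\cap Ag$. By Lemma \ref{lem: matching} and \eqref{eq: right}, applied to $(k,b)$, there is $b'\in\supp q_g$ with
\[
\bar g(\bar s-\bar t)b=(\bar s-\bar t)b'\qquad(s,t\in G^0).
\]
The vectors $(\bar s-\bar t)b$ span a non-zero $G^0$-invariant subspace, hence all of $\Q^n$. So $\bar g$ commutes with the image of $G^0$ in $\Gamma$. Since $q_g$ depends only on $\bar g$, it is $G^0$-invariant. Then it is scalar, a contradiction.

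Thus the field is a normal subgroup $N$. If $N=A$, then $P\subseteq L(A)$. Otherwise $[A,N]$ has finite index in $A$. The vectors with finite $N$-orbit form a $\Gamma$-invariant subspace of $\Q^n$. If it is non-zero, then it is $\Q^n$ and $N/A$ is finite. So Lemma \ref{lem: finite fibres} applies.
\end{proof}

In Corollary \ref{cor: metabelian}, the action $\Gamma\curvearrowright\widehat A$ is Ledrappier's shift \cite{ledrappier}. We need to know that its factors are algebraic, a property related to the isomorphism rigidity of Kitchens and Schmidt \cite{ks}. We give a direct proof, based on the identity Ledrappier used to disprove mixing of order three.

\begin{lem}\label{lem: Ledrappier}
Let $A$ and $\Gamma$ be as in Corollary \ref{cor: metabelian}. Then every $\Gamma$-invariant subalgebra $D\subseteq L(A)$ equals $L(I)$ for an ideal $I$ of the ring $A$.
\end{lem}
\begin{proof}
Let $\gamma_n=z^{2^n}$ and $\gamma_n'=(1+z)^{2^n}=1+\gamma_n$. Then $\gamma_na+\gamma_n'b=\gamma_n(a+b)+b$. This equals $a$ if $a=b$, and it leaves every finite set otherwise. By the density argument of Lemma \ref{lem: matching},
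\[
f_1^{\gamma_n}f_2^{\gamma_n'}\longrightarrow\sum_{a\in A}f_1(a)f_2(a)u_a
\]
weakly, for all $f_1,f_2\in L(A)$. So $D$ is closed under multiplication of Fourier coefficients.

Call a set \emph{saturated} if it is a union of finite sets $Z\subseteq A$ with $\sum_{a\in Z}u_a\in D$. As $A$ has exponent two, a self-adjoint $f\in D$ has real coefficients. We have $\sum_af(a)p(f(a))u_a\in D$ for every polynomial $p$. By uniform approximation, each non-zero level set of $f$ is saturated. Hence the support of any element of $D$ is saturated. It follows that saturated sets are closed under unions, finite intersections, sums and multiplication by elements of $\Gamma$. In particular, the subgroup generated by a saturated set is saturated.

So $I=\supp D$ is a $\Gamma$-invariant subgroup, hence an ideal. Write $I=bA$, where we may assume $b\neq0$. Choose a finite saturated set $Z\subseteq bA$ containing $b$. Let $v_0,v_1,v_\infty$ be the valuations of $\F_2(z)$ at $0,1,\infty$, and let $O_i=\{a\in A:v_i(a)\geq0\}$.

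The principal ideal domain $O_0=\F_2[z,(1+z)^{-1}]$ is additively generated by $\Gamma\cap O_0$. So the $O_0$-module generated by $Z$ is saturated. It lies between $bO_0$ and $z^{-l}bO_0$ for some $l$, so it equals $z^{-j}bO_0$ for some $j$. Multiplying by $z^j$, we see that $bO_0$ is saturated. The same argument applies to $bO_1$ and $bO_\infty$, because $PGL_2(\F_2)$ preserves $A$ and $\Gamma$ and permutes the three valuations transitively. Therefore $b(O_0\cap O_1\cap O_\infty)=\{0,b\}$ is saturated. So $u_b\in D$ and $D=L(I)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: metabelian}]
The group $G=A\rtimes\Gamma$ is i.c.c.\ and linear over $\F_2(z)$. A normal subgroup containing some $g\notin A$ contains the infinite group $(1-\bar g)A$, in which no non-trivial power of $g$ fixes a non-zero element. So every virtually abelian normal subgroup lies in $A$. By Theorem \ref{thm: grading} and Proposition \ref{prop: triples}, $P=P(\pi,N,c)$ for a triple over $A$. As $G/A$ is abelian, each $N_\omega$ is normal, so the field is constant by ergodicity.

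Case 1: $N=A$. Then $P\subseteq L(A)$, and $P$ comes from a normal subgroup by Lemma \ref{lem: Ledrappier}.

Case 2: $N\neq A$. Then $[A,N]$ is a non-zero ideal, so it has finite index in $A$. Also $N$ has no finite orbit on $A\setminus\{0\}$. Hence $P$ comes from a normal subgroup by Lemma \ref{lem: finite fibres}.

Finally, let $G_1=A\rtimes\langle z^2,(1+z)^2\rangle$, which is normal of index four. The ring $A$ is a free module with basis $1,z$ over its subring of squares. The module automorphism exchanging $1$ and $z$ commutes with the action of $G_1$. Its fixed point algebra in $L(A)$ is therefore $G_1$-invariant. This algebra contains $u_1+u_z$ but not $u_z$, so it does not come from a subgroup.
\end{proof}

\begin{remark}\label{rem: sharp}
(1) Theorem \ref{thm: grading} fails for general i.c.c.\ groups. For $A_5\wr\Z$, the center of $L(\bigoplus_\Z A_5)$ is invariant and is not a subgroup algebra \cite{cds,dj}, although the group has no non-trivial virtually abelian normal subgroup.

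(2) Every factor of $G\curvearrowright\widehat A$ occurs in a triple, with $N_\omega=A$. The other two ingredients are needed as well. Let the free group on $\alpha,\beta,s$ act on $A=\Z^2$ so that $\Gamma=\langle\alpha,\beta\rangle$ embeds in $SL_2(\Z)$ and $s$ acts trivially. The semidirect product is i.c.c.\ and linear over $\Q$. The kernel $C$ of the action is free on the elements $s^\gamma$, $\gamma\in\Gamma$.

Given $Z\subseteq X$ with $0<\mu(Z)<1$, let $N_\chi$ be generated by $A$ and the normal closure in $C$ of $\{s^\gamma:\chi\in\gamma Z\}$. This is a non-constant field over $Y=X$. Given instead any unitary $w\in L(A)$, the unitaries $(wu_s)^\gamma$ generate an invariant subalgebra for which $Y$ is a point, $N=A\times C$ and $c_{\chi,\chi'}(s)=w(\chi)/w(\chi')$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ab} V. Alekseev and R. Brugger, \emph{A rigidity result for normalized subfactors}, J. Operator Theory \textbf{86} (2021).

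\bibitem{adjs} T. Amrutam, A. Dudko, Y. Jiang and A. Skalski, \emph{Invariant subalgebras rigidity for von Neumann algebras of groups arising as certain semidirect products}, arXiv:2507.12824.

\bibitem{aho} T. Amrutam, Y. Hartman and H. Oppelmayer, \emph{On the amenable subalgebras of group von Neumann algebras}, J. Funct. Anal. \textbf{288} (2025).

\bibitem{aj} T. Amrutam and Y. Jiang, \emph{On invariant von Neumann subalgebras rigidity property}, J. Funct. Anal. \textbf{284} (2023).

\bibitem{akp} T. Amrutam, M. Klisse and M. Pagliero, \emph{Inner C$^*$-selfless groups}, arXiv:2610.40198.

\bibitem{baumslag} G. Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. \textbf{35} (1972).

\bibitem{bmr} G. Baumslag, A. Myasnikov and V. Remeslennikov, \emph{Algebraic geometry over groups I}, J. Algebra \textbf{219} (1999).

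\bibitem{bryant} R. M. Bryant, \emph{The verbal topology of a group}, J. Algebra \textbf{48} (1977).

\bibitem{cd} I. Chifan and S. Das, \emph{Rigidity results for von Neumann algebras arising from mixing extensions of profinite actions of groups on probability spaces}, Math. Ann. \textbf{378} (2020).

\bibitem{cds} I. Chifan, S. Das and B. Sun, \emph{Invariant subalgebras of von Neumann algebras arising from negatively curved groups}, J. Funct. Anal. \textbf{285} (2023).

\bibitem{dj} A. Dudko and Y. Jiang, \emph{A character approach to the ISR property}, arXiv:2410.14517.

\bibitem{el} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity properties for commuting automorphisms on tori and solenoids}, arXiv:2101.11120.

\bibitem{gr} C. K. Gupta and N. S. Romanovskii, \emph{The property of being equationally Noetherian for some soluble groups}, Algebra Logic \textbf{46} (2007).

\bibitem{jli} Y. Jiang and H. Li, \emph{Classification of invariant subalgebras in a class of factors with property (T)}, arXiv:2601.06353.

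\bibitem{jliu} Y. Jiang and R. Liu, \emph{On invariant subalgebras when the ISR property fails}, arXiv:2601.06350.

\bibitem{jx} Y. Jiang and Q. Xu, \emph{Factors with prescribed number of invariant subalgebras not arising from subgroups}, arXiv:2605.01795.

\bibitem{jz} Y. Jiang and X. Zhou, \emph{An example of an infinite amenable group with the ISR property}, Math. Z. \textbf{307} (2024).

\bibitem{kp} M. Kalantar and N. Panagopoulos, \emph{On invariant subalgebras of group C$^*$ and von Neumann algebras}, Ergodic Theory Dynam. Systems \textbf{43} (2023).

\bibitem{ks} B. Kitchens and K. Schmidt, \emph{Isomorphism rigidity of irreducible algebraic $\Z^d$-actions}, Invent. Math. \textbf{142} (2000).

\bibitem{ledrappier} F. Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et m\'elangeant}, C. R. Acad. Sci. Paris S\'er. A \textbf{287} (1978).

\bibitem{margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

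\bibitem{raghunathan} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{ratner} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. \textbf{134} (1991).

\bibitem{shah} N. A. Shah, \emph{Invariant measures and orbit closures on homogeneous spaces for actions of subgroups generated by unipotent elements}, in: Lie groups and ergodic theory (Mumbai, 1996), Tata Inst. Fund. Res., 1998.

\bibitem{sz} G. Stuck and R. J. Zimmer, \emph{Stabilizers for ergodic actions of higher rank semisimple groups}, Ann. of Math. \textbf{139} (1994).

\bibitem{wielandt} H. Wielandt, \emph{Finite permutation groups}, Academic Press, 1964.

\bibitem{witte} D. Witte, \emph{Measurable quotients of unipotent translations on homogeneous spaces}, Trans. Amer. Math. Soc. \textbf{345} (1994).

\end{thebibliography}

\end{document}
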